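# A short proof of Specter's theorem and of Lubin's conjecture on commuting power series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Specter used $p$-adic Hodge theory to prove that a height-one commuting pair of power series over $\mathbf Z_p$ consists of endomorphisms of a formal group. Berger later gave a proof by $p$-adic analysis. We construct the formal group by comparing coefficients and reducing modulo $p$, quoting only the Weierstrass preparation theorem. The same argument works in every height and over every finite extension of $\mathbf Q_p$.

## 1. Introduction

Let $K$ be a finite extension of $\mathbf Q_p$, with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $k$. Put $A=\mathcal O[[X]]$. A bar denotes reduction modulo $\pi$, and $g^{\circ n}$ is the $n$-th iterate of $g$. The *roots* of a series in $A$ are its roots in the open unit disk $\mathfrak m_{\mathbf C_p}$. For a series in $XA$, *invertible* and *of infinite order* refer to composition.

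Our aim is a simple proof of the main theorem of [Spe18].

**Theorem A (Specter).** *Let $f,u\in X\mathbf Z_p[[X]]$ commute under composition. Suppose that $f'(0)$ is prime in $\mathbf Z_p$, that $f$ has exactly $p$ roots, and that $u$ is invertible of infinite order. Then there is a unique formal group law $F$ over $\mathbf Z_p$ with $f,u\in\operatorname{End}_{\mathbf Z_p}(F)$. It is isomorphic to $\widehat{\mathbb G}_m$ over the ring of integers $W(\overline{\mathbf F}_p)$ of the completed maximal unramified extension of $\mathbf Q_p$.*

The completion is left implicit in Specter's statement. The remark in §5 shows that it is needed.

The content of Theorem A is the existence of $F$. Proving the following more general statement takes no extra work.

**Theorem B.** *Let $f,u\in XA$ commute under composition. Suppose that $f'(0)\in\pi\mathcal O$, that $\bar f\neq0$, and that every iterate of $f$ has only simple roots. Suppose that $u$ is invertible of infinite order. Then there is a unique formal group law $F$ over $\mathcal O$ with $f,u\in\operatorname{End}_{\mathcal O}(F)$.*

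It yields Lubin's conjecture [Sar05, p. 131] in the form stated in [Spe18].

**Corollary C.** *Let $f,u\in XA$ commute, with $f'(0)$ a uniformizer of $\mathcal O$ and $u$ invertible of infinite order. Then there is a unique formal group law $F$ over $\mathcal O$ with $f,u\in\operatorname{End}_{\mathcal O}(F)$.*

### Previous work

The problem comes from Lubin [Lub94]. Special cases of Theorem A were proved in [LMS02], [Sar10] and [SS13]. Specter's proof attaches a Galois character to $(f,u)$, shows that it is crystalline, and recovers a Lubin–Tate series from the crystalline Frobenius.

The simplest earlier proof I know is Berger's [Ber19]. He proves Theorem B under two further assumptions, both automatic for $K=\mathbf Q_p$. The first is that $e(K/\mathbf Q_p)\le p-1$. The second is that the derivatives at $0$ of the invertible series commuting with $f$ contain an open subgroup of $\mathcal O_E^\times$, for some subfield $E\subset K$ containing $f'(0)$. He credits Specter with removing the first assumption when $f'(0)$ is a uniformizer.

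Other cases are treated in [Ber17] and [Poy24]. Most recently, Debaisieux [Deb26] used integral $p$-adic Hodge theory to prove Theorem B for arbitrary $K$ when $f$ has $p$ roots, $f'(0)$ is a uniformizer of $\mathbf Z_p$, and $u'(0)\in\mathbf Z_p^\times$. That paper lists the remaining cases of the conjecture as open.

### What is new

Following Li [Li96] and Berger, we write the candidate group law as $X+\sum c_n(X)Y^n$ and prove by induction that the $c_n$ are integral. The new idea is the induction step. A first non-integral $c_n$, rescaled and reduced modulo $\pi$, would be a $\bar u$-invariant vector field vanishing at $0$. Dividing it by the invariant vector field $\bar c_1$ gives a nonconstant $\bar u$-invariant function. An automorphism of infinite order has no such function.

This step removes the following ingredients of Berger's proof:

- Lubin's structure theorem for $\bar f$;
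- the $\mathbf Z_p$-iterates of $u$, and the auxiliary series $F(X,f^{\circ n}(X))$;
- Li's bound $n!\,c_n\in A$;
- the convergence of the logarithm, the norm estimates on closed disks, and the division by $f^{\circ n}$ followed by a passage to the limit.

The preliminary facts that we share with earlier proofs are credited and proved below. To my knowledge, Theorem B and Corollary C are new in this generality. We do not address Lubin's broader question about series whose iterates have multiple roots.

## 2. Preliminaries

We use the following standard theorem with $R=\mathcal O$ and with $R=k[[X]]$.

**Weierstrass preparation (WP).** *Let $R$ be a complete discrete valuation ring with uniformizer $t$. Every nonzero series in $R[[T]]$ has the form $t^rPU$, where $U$ is a unit of $R[[T]]$ and $P$ is a monic polynomial whose other coefficients lie in $tR$.*

In particular, a nonzero series has finitely many roots in the open unit disk. If it has none over an algebraic closure, it is a constant times a unit.

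**The group law over $K$** (cf. [Lub94, §1]). Let $f\in XA$ and $a=f'(0)$, and suppose $0<|a|<1$. For $L=\sum_{m\ge1}\ell_mX^m\in K[[X]]$, the equation $L\circ f=aL$ says that

$$
(a-a^m)\,\ell_m=\text{the coefficient of }X^m\text{ in }\sum_{i<m}\ell_i\,f(X)^i\qquad(m\ge2).\tag{1}
$$

So there is a unique solution $L$ with $\ell_1=1$, and every solution is a scalar multiple of it. If $g\in XA$ commutes with $f$, then $L\circ g$ is a solution, so $L\circ g=g'(0)L$. Hence

$$F(X,Y)=L^{\circ-1}\bigl(L(X)+L(Y)\bigr)$$

is a formal group law over $K$, and every such $g$ satisfies

$$
F\bigl(g(X),g(Y)\bigr)=g\bigl(F(X,Y)\bigr).\tag{2}
$$

Suppose $G$ is any formal group law over $K$ with $f\in\operatorname{End}(G)$. Then $H=L\bigl(G(L^{\circ-1}(X),L^{\circ-1}(Y))\bigr)$ satisfies $H(aX,aY)=aH(X,Y)$. Thus $H$ is linear, so $H=X+Y$ and $G=F$.

This proves all the uniqueness assertions. For existence, it remains to show that $F$ has coefficients in $\mathcal O$.

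## 3. Three lemmas

In §§3–4 we assume the hypotheses of Theorem B. Note that $a\ne0$, because $0$ is a simple root of $f$.

The first lemma is known; see [Lub94, Cor. 3.2.1] and [Ber19, Criterion A].

**Lemma 1.** *We have $f'=a\varepsilon$ with $\varepsilon\in1+XA$.*

*Proof.* By (WP), it suffices to show that $f'$ has no root. We have $(f'\circ u)\,u'=(u'\circ f)\,f'$, and $u'$ is a unit of $A$. So $u$ permutes the finitely many roots of $f'$, and any such root $z$ is fixed by $u^{\circ m}$ for some $m\ge1$.

The points $f^{\circ n}(z)$ are then all roots of the nonzero series $u^{\circ m}-X$, so they form a finite set. Since $|f(y)|<|y|$ whenever $0<|y|<1$, we must have $f^{\circ n}(z)=0$ for some $n\geq1$. By the chain rule, $(f^{\circ n})'(z)=0$ as well. This contradicts the simplicity of the roots of $f^{\circ n}$. ∎

The next proof starts with the usual rigidity argument. The fact that $\bar u$ has infinite order goes back to [Lub94, §4].

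**Lemma 2.** *If $w\in Xk[[X]]$ and $w\circ\bar u=w$, then $w=0$.*

*Proof.* Suppose that $\bar u$ has finite order. Then some iterate of $u$ has the form $v=X+\pi^rh$, with $r\ge1$, $h\in XA$ and $\bar h\ne0$. By Lemma 1, $\pi$ divides $f'$. Taylor's formula therefore gives

$$f+\pi^r(h\circ f)=v\circ f=f\circ v\equiv f+\pi^rhf'\equiv f\pmod{\pi^{r+1}}.$$

Thus $\bar h\circ\bar f=0$, which is impossible because $\bar h$ and $\bar f$ are nonzero.

So the iterates $\bar u^{\circ i}\in Xk[[X]]$ are pairwise distinct. Each is a root, in the variable $T$, of $w(T)-w(X)\in k[[X]][[T]]$. By (WP) this series is zero, so $w=0$. ∎

**Lemma 3.** *Let $\alpha\in\mathcal O$, and let $b=\sum b_mX^m\in K[[X]]$ with $b_0\in\mathcal O$. If $\varepsilon b-\alpha\,(b\circ f)\in A$, then $b\in A$.*

*Proof.* For $m\ge1$, the coefficient of $X^m$ in $\varepsilon b-\alpha\,(b\circ f)$ is $(1-\alpha a^m)b_m$ plus an $\mathcal O$-linear combination of $b_0,\dots,b_{m-1}$. Since $1-\alpha a^m$ is a unit, induction gives $b_m\in\mathcal O$. ∎

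## 4. Proof of Theorem B

The law $F$ depends only on $f$. In proving its integrality we may therefore replace $u$ by an iterate and assume $u'(0)\equiv1\pmod\pi$. Write

$$F(X,Y)=X+\sum_{n\ge1}c_n(X)\,Y^n,\qquad c_n\in K[[X]].$$

Since $F(0,Y)=Y$, we have $c_1(0)=1$, and $c_n(0)=0$ for $n\ge2$. For $g\in\{f,u\}$, Taylor's formula turns (2) into

$$
\sum_{j\ge1}c_j\bigl(g(X)\bigr)\,g(Y)^j=\sum_{i\ge1}\frac{g^{(i)}(X)}{i!}\Bigl(\sum_{j\ge1}c_j(X)Y^j\Bigr)^{i},\tag{3}
$$

where each $g^{(i)}/i!$ lies in $A$. We prove that $c_n\in A$ by induction on $n$.

**The case $n=1$.** The coefficient of $Y$ in (3) gives

$$
g'\,c_1=g'(0)\,(c_1\circ g).\tag{4}
$$

For $g=f$ this reads $\varepsilon c_1-c_1\circ f=0$. By Lemma 3, $c_1\in A$. Since $c_1(0)=1$, it is a unit of $A$.

**The induction step.** Let $n\ge2$ and assume $c_1,\dots,c_{n-1}\in A$. Compare coefficients of $Y^n$ in (3). On the left, the terms with $j<n$ contribute elements of $A$. On the right, so do the terms with $i\ge2$, since their contributions involve only $c_1,\dots,c_{n-1}$. Hence

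$$
g'\,c_n-g'(0)^n\,(c_n\circ g)\in A.\tag{5}
$$

For $g=f$ this reads $\varepsilon\cdot(ac_n)-a^{n-1}\bigl((ac_n)\circ f\bigr)\in A$. By Lemma 3, $ac_n\in A$.

Suppose that $c_n\notin A$. Since $ac_n\in A$, there is an $r\ge1$ such that $b=\pi^rc_n$ lies in $A$ and $\bar b\ne0$. Now take $g=u$. Multiplying (5) by $\pi^r$ and reducing modulo $\pi$, and also reducing (4), we obtain

$$\bar b\circ\bar u=\bar u'\,\bar b,\qquad \bar c_1\circ\bar u=\bar u'\,\bar c_1 .$$

Both $\bar u'$ and $\bar c_1$ are units of $k[[X]]$, so $w=\bar b/\bar c_1$ satisfies $w\circ\bar u=w$. But $w\neq0$, and $w(0)=0$ because $c_n(0)=0$. This contradicts Lemma 2.

Hence $c_n\in A$ for every $n$, and $F\in\mathcal O[[X,Y]]$. ∎

## 5. Proofs of Corollary C and Theorem A

Write $f=Xh$, so that $h(0)=a$.

**Lemma 4.** *If $a$ is a uniformizer and $\bar f\ne0$, then every iterate of $f$ has only simple roots.*

*Proof.* We have $f^{\circ n}=X\prod_{i=0}^{n-1}(h\circ f^{\circ i})$. Each $h\circ f^{\circ i}$ has nonzero reduction and constant term $a$. By (WP) it is a unit times an Eisenstein polynomial, so its roots are simple and nonzero. Distinct factors have no common root: if $h(f^{\circ i}(z))=0$ and $j>i$, then $f^{\circ j}(z)=0$, so $h(f^{\circ j}(z))=a\neq0$. ∎

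*Proof of Corollary C.* If $\bar f\ne0$, apply Lemma 4 and Theorem B. If $\bar f=0$, then $f\in aA$, and (1) shows by induction that every $\ell_m$ lies in $\mathcal O$. So $L$, $L^{\circ-1}$ and $F$ are integral. ∎

*Proof of Theorem A.* The existence and uniqueness of $F$ are the case $K=\mathbf Q_p$ of Corollary C.

We check that $F$ has height one. If $\bar f$ were zero, then $h/a$ would be a unit and $f$ would have only one root. So $\bar f\ne0$. The $p$ roots of $f$ are simple by Lemma 4, so $\bar f$ has $X$-adic valuation $p$ by (WP).

The coefficients of $[c]=L^{\circ-1}(cL)$ are polynomials in $c$. They are integral for $c\in\mathbf N$ because $F$ is integral, and hence for all $c\in\mathbf Z_p$ by continuity. Now $f=[a]$, so $[p]=[p/a]\circ f$, and $[p/a]$ is invertible over $\mathbf Z_p$. Thus the reduction of $[p]$ has $X$-adic valuation $p$, which says that $F$ has height one.

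As in [Spe18], the last assertion follows from the classical classification of height-one groups. The precise results are these.

- One-dimensional formal group laws of the same height over an algebraically closed field of characteristic $p$ are isomorphic [Laz55, Théorème IV].
- Any two lifts of a height-one law over $\overline{\mathbf F}_p$ to $W(\overline{\mathbf F}_p)$ are isomorphic [LT66, Theorem 3.1, for height one].

By the first, $\bar F\cong\widehat{\mathbb G}_m$ over $\overline{\mathbf F}_p$. Lift the coefficients of an isomorphism to $W(\overline{\mathbf F}_p)$ and conjugate $F$ by the resulting series. This gives a lift of the multiplicative law, which is isomorphic to $\widehat{\mathbb G}_m$ by the second result. ∎

**Remark (the completion is needed).** Let $a=p(1+p)$ and $f=aX+X^p$. Let $F$ be the Lubin–Tate law of $f$ [LT65], and let $u=[1+p]$. This pair satisfies the hypotheses of Theorem A.

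Suppose $\theta\colon F\to\widehat{\mathbb G}_m$ were an isomorphism over the uncompleted ring. Then $\theta=\exp(cL)-1$ with $c=\theta'(0)$, so $\theta$ is defined over an unramified extension of some finite degree $d$. Hence $\bar\theta$ commutes with $X^{p^d}=\bar f^{\circ d}$, and

$$(1+X)^{a^d}-1=\theta\circ f^{\circ d}\circ\theta^{\circ-1}\equiv(1+X)^{p^d}-1\pmod p.$$

This forces $a^d=p^d$, which is false.

## References

- [Ber17] L. Berger, *Lubin's conjecture for full $p$-adic dynamical systems*, Publ. Math. Besançon Algèbre Théorie Nr. 2016 (2017), 19–24.
- [Ber19] L. Berger, *Nonarchimedean dynamical systems and formal groups*, Proc. Amer. Math. Soc. 147 (2019), 1413–1419.
- [Deb26] M. Debaisieux, *Lubin's conjecture for height-one $p$-adic dynamical systems*, arXiv:2607.03257 (2026).
- [Laz55] M. Lazard, *Sur les groupes de Lie formels à un paramètre*, Bull. Soc. Math. France 83 (1955), 251–274.
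- [Li96] H.-C. Li, *When is a $p$-adic power series an endomorphism of a formal group?*, Proc. Amer. Math. Soc. 124 (1996), 2325–2329.
- [LMS02] F. Laubie, A. Movahhedi and A. Salinier, *Systèmes dynamiques non archimédiens et corps des normes*, Compositio Math. 132 (2002), 57–98.
- [LT65] J. Lubin and J. Tate, *Formal complex multiplication in local fields*, Ann. of Math. 81 (1965), 380–387.
- [LT66] J. Lubin and J. Tate, *Formal moduli for one-parameter formal Lie groups*, Bull. Soc. Math. France 94 (1966), 49–59.
- [Lub94] J. Lubin, *Nonarchimedean dynamical systems*, Compositio Math. 94 (1994), 321–346.
- [Poy24] L. Poyeton, *A criterion for Lubin's conjecture*, Rend. Sem. Mat. Univ. Padova (2024), doi:10.4171/RSMUP/161.
- [Sar05] G. Sarkis, *On lifting commutative dynamical systems*, J. Algebra 293 (2005), 130–154.
- [Sar10] G. Sarkis, *Height-one commuting power series over $\mathbf Z_p$*, Bull. Lond. Math. Soc. 42 (2010), 381–387.
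- [Spe18] J. Specter, *The crystalline period of a height one $p$-adic dynamical system*, Trans. Amer. Math. Soc. 370 (2018), 3591–3608. Statements are quoted from arXiv:1501.04611.
- [SS13] G. Sarkis and J. Specter, *Galois extensions of height-one commuting dynamical systems*, J. Théor. Nombres Bordeaux 25 (2013), 163–178.
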